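\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\bd}{\partial_\infty}
\newcommand{\ap}{\mathfrak{a}^+}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathrm{pr}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[A Tits alternative for all buildings]{A Tits alternative for all buildings, and its failure for $\CAT(0)$ spaces of dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
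We prove that a group with a non-elementary action on a building contains a non-abelian free subgroup. The building may be an $\R$-building of any type, or a building of any Coxeter type of finite rank. The proof uses random walks, which we show to be hyperbolic with high probability under a first moment assumption alone. We also prove that the alternative does not extend to finite-dimensional $\CAT(0)$ spaces: there is a finitely generated infinite torsion group with a proper non-elementary action on a complete $\CAT(0)$ space of dimension $2$.
\end{abstract}
\maketitle

\section{Introduction}

A finitely generated linear group is virtually solvable unless it has a non-abelian free subgroup. Since Tits proved this \cite{Tit72}, similar dichotomies have been found in many situations of non-positive curvature, for instance for hyperbolic groups \cite{Gro87} and for $\CAT(0)$ cube complexes \cite{SW05}. It has long been asked which actions on $\CAT(0)$ spaces obey one. We show that actions on buildings always do, and that actions on general $\CAT(0)$ spaces of dimension $2$ do not.

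The closest earlier result is due to Le Bars, L\'ecureux and Schillewaert \cite{LLS24}, who treat affine buildings of type $\tilde A_2$ and leave the types $\tilde C_2$ and $\tilde G_2$ open. Osajda and Przytycki \cite{OP22} treat $2$-dimensional $\CAT(0)$ complexes, for actions with cell stabilizers of bounded order. In groups acting geometrically, free subgroups were found by Ballmann and Brin \cite{BB95} for $2$-dimensional affine buildings, and by Karpinski, Osajda and Przytycki \cite{KOP24} for buildings of any Coxeter type; see also \cite{Sta24}.

In this paper a \emph{building} is a $\CAT(0)$ space of one of two kinds. It is either an \emph{affine building} in the sense of \cite{Par00}, which need not be discrete or complete, or a \emph{combinatorial building}, by which we mean the Davis realization of a building of finite rank. As in \cite{LLS24}, an action on a $\CAT(0)$ space $X$ is \emph{non-elementary} if it has no bounded orbit in $X$ and no finite orbit in $\bd X$. A \emph{Schottky subgroup} is a free subgroup of rank $2$ whose orbit maps are quasi-isometric embeddings.

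\begin{thmi}\label{A}
A group with a non-elementary action on a building contains a Schottky subgroup.
\end{thmi}

\begin{rem}
Groups act on buildings by automorphisms. Those which preserve types form a subgroup of finite index, so in Theorems \ref{A} and \ref{B} we may assume that the action is type-preserving. We do so throughout.
\end{rem}

We also describe the groups for which no Schottky subgroup exists. An action is \emph{wandering} if every point has a neighborhood $U$ such that $gU$ meets $U$ for only finitely many $g$.

\begin{thmi}\label{B}
Let $G$ be a finitely generated group acting on a building $X$, with no Schottky subgroup. Then there are a finite-index subgroup $G_0$ and a homomorphism $\chi\colon G_0\to\R^k$, with $k\leq\dim X$, such that every finitely generated subgroup of $\ker\chi$ fixes a point of $X$.

If the point stabilizers have uniformly bounded order, then $G$ is virtually abelian. If moreover the action is wandering, the rank of $G$ is at most $\dim X$.
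\end{thmi}

This extends \cite[Theorem B]{LLS24} to all buildings. It also gives the Tits alternative for all finitely generated subgroups of the lattices considered in \cite{KOP24}.

Both theorems rest on a result about the random walk $Z_n=g_1\cdots g_n$, whose increments are independent with law $\mu$. For symmetric $\mu$ with finite second moment, $Z_n$ is known to be hyperbolic with probability tending to $1$. This was proved in type $\tilde A_2$ in \cite[Theorem D]{LLS24}, and recently in all affine types by Schillewaert \cite{Sch26}, who also proved the local-to-global fixed point theorem in that generality. We remove the symmetry assumption, lower the moment, and control all words in two random elements. The terminology is recalled in Sections \ref{sec:buildings} and \ref{sec:stat}.

\begin{thmi}\label{C}
Let $G$ be a countable group with a non-elementary type-preserving action on a building $X$, and let $\mu$ be an admissible probability measure on $G$ with finite first moment. There is $c>0$ such that
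\[
\PP\big(Z_n\text{ is hyperbolic, with translation length at least }cn\big)\underset{n\to\infty}{\longrightarrow}1 .
\]
Moreover:
\begin{enumerate}[label=(\roman*)]
\item if $X$ is affine, the translation vector of $Z_n$, divided by $n$, converges in probability to the Lyapunov vector $\lambda\neq0$;
\item if $\mu$ is symmetric, two independent copies of $Z_n$ freely generate a Schottky subgroup with probability tending to $1$.
\end{enumerate}
\end{thmi}

In type $\tilde A_2$ the Lyapunov vector of a symmetric measure is regular, so (i) gives the strong regularity of \cite[Theorem D]{LLS24} under a first moment assumption. In other types strong regularity can fail, as explained in \cite{LLS24}. For linear groups, (i) and (ii) correspond to results of Aoun and Sert \cite{AS21} and Aoun \cite{Aou11}.

One would like Theorem \ref{A} to hold for every complete $\CAT(0)$ space of finite dimension. Our last result shows that it does not.

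\begin{thmi}\label{D}
There exist finitely generated groups $G$, with a metrically proper non-elementary action on a complete $\CAT(0)$ space of dimension $2$, of each of the following kinds:
\begin{enumerate}[label=(\roman*)]
\item $G$ is a torsion group;
\item $G$ acts freely and has no non-abelian free subgroup.
\end{enumerate}
These groups are not amenable.
\end{thmi}

A finitely generated torsion group acting on a complete finite-dimensional $\CAT(0)$ space is known to fix a point if it has subexponential growth \cite{IK24}, if it has bounded exponent \cite{HIJKW26}, or if the action has a uniform elliptic gap \cite{Sch26}. By (i), torsion alone is not enough. By (ii), the theorem of Osajda and Przytycki does not extend from complexes to spaces.

\begin{rem}
The spaces of Theorem \ref{D} are obtained as ultralimits of complexes whose metrics change at every stage. We do not settle the Tits alternative for cocompact actions or for complexes with finitely many shapes, nor the conjecture on complexes in \cite[Conjecture 1.5]{NOP22}.
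\end{rem}

\section{Buildings}\label{sec:buildings}

\subsection{Finite-dimensional $\CAT(0)$ spaces}

Our general reference is \cite{BH99}. Dimension means Kleiner's geometric dimension, and a flat may be reduced to a point. We have $\dim(Y\times\R)=\dim Y+1$, and spaces of dimension at most $1$ are $\R$-trees. An ultralimit of $\CAT(0)$ spaces of dimension at most $r$ is a complete $\CAT(0)$ space of dimension at most $r$ \cite[\S2.1]{CL10}.

Let $X$ be a complete $\CAT(0)$ space of finite dimension. We use three results of Caprace and Lytchak.
\begin{enumerate}[label=(CL\arabic*)]
\item\label{CL1} If a nested family of non-empty closed convex sets has empty intersection, the intersection $\Xi$ of their boundaries is non-empty, of intrinsic radius at most $\pi/2$ \cite[Theorem 1.1]{CL10}. Hence the stabilizer of $\Xi$ fixes a point of $\bd X$ \cite[Proposition 1.4]{BL05}.
\item\label{CL2} A group of isometries with no fixed point in $\bd X$ has a minimal non-empty closed convex invariant subset \cite[Proposition 1.8]{CL10}.
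\item\label{CL3} Let $\mathcal H$ be the closure, for pointwise convergence, of the set of functions $d(x,\cdot)-d(x,o)$, $x\in X$. If $X$ is not a point, its isometry group acts minimally, and $\mathcal H$ contains an affine function (possibly constant), then $X$ splits off a factor $\R$ \cite[Proposition 4.8]{CL10}.
\end{enumerate}

If $G$ acts on $X$ and $\sup_n d(x_n,gx_n)<\infty$ for each $g$, then $G$ acts on the ultralimit $\lim_\omega(X,x_n)$. A space obtained by finitely many such steps will be called a \emph{limit} of $X$. A group generated by a finite set $S$ \emph{almost fixes a point} if $\inf_x\max_{s\in S}d(x,sx)=0$. If this holds in a limit of $X$, it holds in $X$. The following standard lemma can be found in \cite[Lemma 2.1]{HIJKW26}.

\begin{lem}\label{lem:ray}
Suppose that $G$ fixes the endpoint of a ray $r$, and let $(X',o')=\lim_\omega(X,r(n))$. Then $d(o',go')\leq d(r(0),gr(0))$ for all $g$. Moreover $G$ preserves a closed convex subset $Y\times\R$ containing $o'$, and acts on it by a product action, by translations on $\R$.
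\end{lem}

\begin{proof}
The function $t\mapsto d(r(t),gr(t))$ is non-increasing. So $r$ converges to a line of $X'$ which is parallel to its translates, with the same orientation. Take its parallel set.
\end{proof}

\subsection{Affine buildings}

Let $X$ be an affine building, with its maximal atlas. Let $W_0$ be its finite Weyl group, $\ap$ the closed fundamental chamber, and $j$ the opposition involution. We write $\theta(x,y)\in\ap$ for the type of a segment, so that $|\theta(x,y)|=d(x,y)$ and $\theta(y,x)=j\theta(x,y)$. The type of a point of $\bd X$ is a unit vector of $\ap$.

We rely on \emph{angle rigidity} \cite[\S4.1]{KL97}: the angle between two segments or rays of types $u$ and $v$, issued from the same point, belongs to the finite set
\begin{equation}\label{eq:rigid}
\{\angle(u,wv)\mid w\in W_0\},
\end{equation}
whose minimum is $\angle(u,v)$. If $\xi\in\bd X$ has type $v$, convexity of the Busemann function $b_\xi$ therefore gives
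\[
b_\xi(x)-b_\xi(y)\leq d(x,y)\cos\angle_x(\xi,y)\leq\langle v,\theta(x,y)\rangle .
\]
Equality holds for a suitable $\xi$ in an apartment containing $x$ and $y$. It follows that
\begin{equation}\label{eq:triangle}
\langle v,\theta(x,z)\rangle\leq\langle v,\theta(x,y)\rangle+\langle v,\theta(y,z)\rangle\qquad(v\in\ap).
\end{equation}

Ultralimits of $X$ are complete affine buildings with the same group $W_0$; see \cite[Theorem 5.1.1]{KL97} and \cite[Lemma 4.4]{Str11}. Every isometry of $X$ is elliptic or hyperbolic, by \cite[Corollaire 4.2]{Par00} and \cite[Theorem E]{LLS24}. The \emph{translation vector} of a hyperbolic element $g$ is $\theta(x,gx)$, for $x$ on an axis. The element is \emph{strongly regular} when this vector lies in the interior of $\ap$.

\subsection{Combinatorial buildings}\label{sec:comb}

Let $X$ be a combinatorial building with Weyl group $W$; see \cite{AB08,Dav98}. It is a complete $\CAT(0)$ simplicial complex with finitely many shapes, so its automorphisms are elliptic or hyperbolic \cite{Bri99}. We identify a chamber with its center. On chambers, the gallery distance $|x,y|$ is bi-Lipschitz to $d$. Since roots are convex, each point of $[x,y]$ lies in a chamber of some minimal gallery from $x$ to $y$.

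There are $\eps_0,C_0>0$ such that
\begin{equation}\label{eq:star}
\parbox{0.82\textwidth}{for each $x\in X$, the elements moving $x$ by less than $\eps_0$ have a common fixed point within distance $C_0$ of $x$.}
\end{equation}
Indeed, let $v$ be a vertex with largest barycentric coordinate at $x$. If $gx$ is close to $x$, then $v$ and $gv$ both have positive coordinate at $gx$. They lie in a common simplex and have the same type, so they are equal. Property \eqref{eq:star} passes to limits of $X$.

Given chambers $x,y$, choose an apartment containing them, and order by inclusion the $|x,y|$ roots which contain $y$ but not $x$. This poset depends only on the Weyl distance from $x$ to $y$.

\begin{Def}
For $k\geq0$, let $d_k(x,y)$ be the largest cardinality of a union of $k$ chains in this poset.
\end{Def}

The function $d_k$ is symmetric and invariant. Replacing $y$ by an adjacent chamber adds or removes at most one element of the poset, so $d_k$ is $1$-Lipschitz in each variable for the gallery distance. Clearly $d_k(x,z)\leq d_k(x,y)+d_k(y,z)$ when $y$ is on a minimal gallery from $x$ to $z$. The walls of an antichain cross pairwise, and Niblo and Reeves \cite{NR03} proved that such a family has size at most some $D=D(W)$. By Dilworth's theorem,
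\[
0=d_0(x,y)\leq d_1(x,y)\leq\dots\leq d_D(x,y)=|x,y|.
\]

\subsection{Invariant flats}

\begin{lem}\label{lem:flat}
Let $G$ act on a building $X$ and preserve a flat $E$ in a limit of $X$. Then a finite-index subgroup of $G$ acts by translations on a non-empty affine subspace of $E$.
\end{lem}

\begin{proof}
If $X$ is affine, $E$ lies in an apartment \cite[Proposition 4.6.1]{KL97}. So $\bd E$ has finitely many points of each type, and the linear part of the action on $E$ is finite.

If $X$ is combinatorial, take a very large regular simplex in $E$, of full dimension. By \eqref{eq:star} and projection to $E$, an element moving each vertex by less than $\eps_0$ fixes a point of $E$ within $C_0$ of each vertex. It then acts trivially on $E$. So $G$ has discrete image in the isometry group of $E$, and Bieberbach's theorem applies.
\end{proof}

\subsection{Reduction: completeness and countability}

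The completion $\bar X$ of an affine building is a closed convex subset of its ultrapower, and $\bd\bar X=\bd X$ \cite[Proposition 2.6]{LLS24}. So a non-elementary action on $X$ is non-elementary on $\bar X$.

\begin{lem}\label{lem:countable}
Let $G$ act non-elementarily on a complete $\CAT(0)$ space. Then some countable subgroup $H$ acts non-elementarily on an $H$-invariant closed convex subset $Y$.
\end{lem}

\begin{proof}
Fix a point $o$. For a finite set $A$ put $\phi_g(A)=\max_{x\in A}d(gx,A)-d(o,go)$. Closing up countably many times, we obtain a countable subgroup $H$ with unbounded orbits and a countable $H$-invariant set $Y_0\ni o$, stable under taking midpoints, such that
\[
\sup_{h\in H}\phi_h(A)=\sup_{g\in G}\phi_g(A)\qquad\text{for all finite }A\subset Y_0 .
\]
By continuity this holds for finite subsets of the closure $Y$ of $Y_0$, which is convex.

Suppose that $\Xi\subset\bd Y$ is a finite $H$-orbit. Let $A_t$ be the set of points at distance $t$ on the rays from $o$ to $\Xi$. Then $\phi_h(A_t)\leq0$ for all $h\in H$, hence $\phi_g(A_t)\leq0$ for all $g\in G$. Letting $t\to\infty$ we see that $G$ preserves $\Xi$, a contradiction.
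\end{proof}

\section{Stationary measures}\label{sec:stat}

\subsection{Generalities}

Let $G$ be a countable group acting on a metric space $X$ with basepoint $o$. A probability measure $\mu$ on $G$ is \emph{admissible} if its support generates $G$ as a semigroup. It has \emph{finite first moment} if $\sum_g\mu(g)d(o,go)<\infty$, which we assume from now on. By Kingman's theorem, $d(o,Z_no)/n$ converges almost surely and in $L^1$ to a constant $\ell$, the \emph{drift}.

\subsection{Positivity of the drift}

The next proposition was proved by Izeki \cite{Ize23}, using harmonic maps, for symmetric measures with finite second moment. Our proof adapts the treatment of amenable groups in \cite{CL10}, with a stationary measure in place of an invariant one.

\begin{prop}\label{prop:drift}
Let $X$ be a complete $\CAT(0)$ space of finite dimension, and let $\mu$ be admissible. If $\ell=0$, then $G$ fixes a point of $\bd X$ or preserves a flat.
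\end{prop}

\begin{proof}
Suppose that $G$ fixes no point of $\bd X$. By \ref{CL2} we may assume that the action is minimal. Consider the canonical splitting $X=\R^n\times Y$ \cite[II.6.15]{BH99}. If $Y$ is a point, we are done. Otherwise $G$ acts on $Y$ minimally, with zero drift and no fixed point at infinity. So it remains to reach a contradiction when $X$ is not a point and has no Euclidean factor.

The group acts on the compact space $\mathcal H$ of \ref{CL3} by $(gh)(y)=h(g^{-1}y)-h(g^{-1}o)$. Choose a Radon probability measure $m$ on $\mathcal H$ with $\sum_g\mu(g)g^{-1}_*m=m$, and put $\Phi(y)=\int h(y)\,dm(h)$. This function is convex and $1$-Lipschitz, and $\Phi(o)=0$. Stationarity gives
\[
\sum_g\mu(g)\Phi(gy)=\Phi(y)+a,\qquad\text{where } a=\sum_g\mu(g)\Phi(go).
\]
Hence $n|a|=|\EE\,\Phi(Z_no)|\leq\EE\,d(o,Z_no)$, so $a=0$. Let $\sigma(\xi)=\lim_t\Phi(r(t))/t$, where $r$ is any ray to $\xi$. By dominated convergence,
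\[
\sum_g\mu(g)\Phi(gy)=\Phi(y)\qquad\text{and}\qquad\sum_g\mu(g)\sigma(g\xi)=\sigma(\xi).
\]
As $\mu$ is admissible, the set of minimizers of $\Phi$ and that of $\sigma$ are $G$-invariant.

Suppose that $s=\inf\sigma$ is negative. Apply convexity of $\Phi$ at the midpoints between the rays from $o$ to $\xi$ and $\xi'$. These midpoints escape at speed $\cos(\angle(\xi,\xi')/2)$, and converge in $\bd X$ if this speed is positive \cite[proof of II.9.13]{BH99}. We get
\[
\sigma(\xi)+\sigma(\xi')\geq2s\cos\big(\angle(\xi,\xi')/2\big).
\]
So minimizing sequences are Cauchy for the angular metric. This metric is complete and $\sigma$ is Lipschitz for it. Thus $\sigma$ has a unique minimizer, which is fixed by $G$, a contradiction.

Therefore $\sigma\geq0$, and $\Xi=\{\sigma=0\}$ is invariant. Now $\Xi$ is the intersection of the boundaries of the non-empty sublevel sets of $\Phi$. By \ref{CL1}, $\Phi$ must attain its minimum, and by minimality it is constant. Since all elements of $\mathcal H$ are convex, those in the support of $m$ are affine. This contradicts \ref{CL3}.
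\end{proof}

Together with Lemma \ref{lem:flat} this gives the following.

\begin{cor}\label{cor:drift}
Let $X$ be a building and let $\mu$ be admissible. If $G$ acts non-elementarily on an invariant closed convex subset of $\bar X$, then $\ell>0$.
\end{cor}

\subsection{Laws of large numbers}

If $X$ is an affine building, \eqref{eq:triangle} and Kingman's theorem show that $\theta(o,Z_no)/n$ converges almost surely to a vector $\lambda\in\ap$ of norm $\ell$ (compare \cite{PW15}). This is the \emph{Lyapunov vector}. If $\mu$ is symmetric then $j\lambda=\lambda$, which in type $\tilde A_2$ forces $\lambda$ to be regular or zero.

In a combinatorial building we take $o$ to be a chamber.

\begin{lem}\label{lem:lln}
Let $X$ be a combinatorial building and assume that $\ell>0$. For each $k$, $d_k(o,Z_no)/n$ converges in probability to a constant $\ell_k$.
\end{lem}

\begin{proof}
Extend $d_k$ to pairs of points by taking the maximum over the chambers containing them. For some constant $C$, it changes by at most $C(1+t)$ when one argument moves by $t$, and $d_k(x,z)\leq d_k(x,y)+d_k(y,z)+C$ for $y\in[x,z]$.

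By the theorem of Karlsson and Margulis \cite{KM99}, there is almost surely a ray $r_\omega$ from $o$ such that $e_n=d(Z_no,r_\omega(\ell n))$ is $o(n)$. By uniform integrability, $\EE\,e_n=o(n)$. Let $T$ be the shift on the sequence of increments. The rays $r_\omega$ and $Z_nr_{T^n\omega}$ are asymptotic, so
\[
d\big(r_\omega(\ell(n+m)),Z_nr_{T^n\omega}(\ell m)\big)\leq e_n .
\]
After enlarging $C$, the functions $F_n=d_k(o,r_\omega(\ell n))$ thus satisfy
\[
F_{n+m}\leq F_n+C(1+e_n)+F_m\circ T^n .
\]
Iterate this with $n$ fixed and apply the ergodic theorem to $T^n$. We obtain $\limsup_mF_m/m\leq\EE(F_n+C(1+e_n))/n$ almost surely. So $\limsup F_m/m$ is almost surely at most $\ell_k:=\liminf\EE F_n/n$. Since $F_m/m$ is uniformly bounded, it converges to $\ell_k$ in $L^1$. Finally $|d_k(o,Z_no)-F_n|\leq C(1+e_n)$.
\end{proof}

\section{Hyperbolic elements}

We prove that a path which is nearly straight at each vertex, and whose segments have nearly the same type, makes linear progress. The point is that errors do not accumulate along the path.

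\subsection{Straight paths in affine buildings}

The following is a variant of the results of Kapovich, Leeb and Porti on straight paths \cite{KLP18}. No regularity of $\lambda$ is needed.

\begin{lem}\label{lem:affine}
Let $X$ be an affine building, $\lambda\in\ap$ a unit vector and $\eta>0$. There is $\eps>0$ such that, if $L>0$ and the points $y_0,\dots,y_m$, $m\geq2$, satisfy
\[
|\theta(y_i,y_{i+1})-L\lambda|\leq\eps L\qquad\text{and}\qquad d(y_{i-1},y_{i+1})\geq(2-\eps)L
\]
for all $i$, then $d(y_0,y_m)\geq(1-\eta)mL-3L$.
\end{lem}

\begin{proof}
Let $x_i$ be the midpoint of $[y_i,y_{i+1}]$. Then $d(x_i,x_{i+1})\geq(1-2\eps)L$, so the triangle $(x_i,y_{i+1},x_{i+1})$ has angles $O(\sqrt\eps)$ at $x_i$ and $x_{i+1}$. Using \eqref{eq:rigid} to compare types, we get, for some $\delta=O(\sqrt\eps)$,
\[
\angle_{x_i}(x_{i-1},x_{i+1})\geq\pi-\delta\qquad\text{and}\qquad\angle(\theta(x_i,x_{i+1}),\lambda)\leq\delta .
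\]
Choose $\eps$ so small that distinct points of $W_0\lambda$ make an angle larger than $3\delta$. By \eqref{eq:rigid}, for any $\xi\in\bd X$ of type $j\lambda$,
\begin{equation}\label{eq:gap}
\angle_{x_i}(\xi,x_{i+1})\geq\pi-2\delta\quad\Longrightarrow\quad\angle_{x_i}(\xi,x_{i+1})\geq\pi-\delta .
\end{equation}

In an apartment containing $x_0$ and $x_1$, choose $\xi$ of type $j\lambda$ with $\angle_{x_0}(\xi,x_1)\geq\pi-\delta$. Suppose that $\angle_{x_i}(\xi,x_{i+1})\geq\pi-\delta$. By convexity, $b_\xi$ has slope at least $\cos\delta$ all along $[x_i,x_{i+1}]$. In particular $\angle_{x_{i+1}}(\xi,x_i)\leq\delta$. Hence $\angle_{x_{i+1}}(\xi,x_{i+2})\geq\pi-2\delta$, which \eqref{eq:gap} improves to $\pi-\delta$. By induction,
\[
d(x_0,x_{m-1})\geq b_\xi(x_{m-1})-b_\xi(x_0)\geq(m-1)(1-2\eps)L\cos\delta ,
\]
and the lemma follows for small $\eps$.
\end{proof}

\subsection{Straight paths in combinatorial buildings}

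Here the role of \eqref{eq:gap} is played by nested roots. Let $c_0,\dots,c_M$ be a minimal gallery in an apartment $A$, and let $\alpha_t$ be the root of $A$ containing $c_t$ but not $c_{t-1}$. For a chamber $z$ of $X$, define the \emph{defect}
\[
\Delta(t)=t-\big(|z,c_t|-|z,c_0|\big).
\]
Its increments are $0$, $1$ or $2$.

\begin{lem}\label{lem:defect}
If $\Delta(t)>\Delta(t-1)$, then $\Delta(t-1)\geq2\,\#\{i<t\mid\alpha_i\supset\alpha_t\}$.
\end{lem}

\begin{proof}
Let $p$ be the image of $z$ under the retraction onto $A$ centered at $c_{t-1}$. Then $|p,c_{t-1}|=|z,c_{t-1}|$, and $|p,c_i|\leq|z,c_i|$ for all $i$. By assumption $|p,c_t|\leq|z,c_t|\leq|p,c_{t-1}|$, so $p\in\alpha_t$. Thus each step $i<t$ with $\alpha_i\supset\alpha_t$ decreases the distance to $p$. If there are $q$ such steps, then
\[
|z,c_{t-1}|-|z,c_0|\leq|p,c_{t-1}|-|p,c_0|\leq t-1-2q.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:comb}
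Let $k\geq1$, $L>0$ and $0<15\eps<\kappa\leq1$. Let $y_0,\dots,y_m$ be chambers such that, for all $i$:
\begin{enumerate}
\item $(1-\eps)L\leq|y_i,y_{i+1}|\leq(1+\eps)L$ and $d_{k-1}(y_i,y_{i+1})\leq(1-\kappa)L$;
\item $d_k(y_{i-1},y_{i+1})\geq(2-\eps)L$;
\item some minimal gallery from $y_{i-1}$ to $y_{i+1}$ passes within gallery distance $\eps L$ of $y_i$.
\end{enumerate}
Then $|y_0,y_m|\geq(1-9\eps)mL$.
\end{lem}

\begin{proof}
Put $z=y_0$. We prove by induction that $|z,y_{i+1}|-|z,y_i|\geq(1-9\eps)L$, the case $i=0$ being clear. Let $c_0,\dots,c_M$ be the gallery given by (3), with $|c_s,y_i|\leq\eps L$. Both $s$ and $M-s$ are within $2\eps L$ of $L$, and $M\leq2(1+\eps)L$.

By (2), there are $k$ disjoint chains covering all but at most $3\eps L$ of the roots $\alpha_t$. Any $k-1$ of them cover at most $d_{k-1}(c_0,c_s)\leq(1-\kappa+\eps)L$ of the roots $\alpha_1,\dots,\alpha_s$. So each chain contains at least $(\kappa-6\eps)L$ of these first $s$ roots. Consequently every covered root $\alpha_t$ with $t>s$ is contained in at least $(\kappa-6\eps)L$ earlier ones.

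The induction hypothesis gives
\[
\Delta(s)\leq(1+2\eps)L-(1-9\eps)L+\eps L=12\eps L .
\]
Suppose that the defect increases at some step $t>s$ with $\alpha_t$ covered, and take the first such $t$. The uncovered roots contribute at most $6\eps L$, so $\Delta(t-1)\leq18\eps L$. But Lemma \ref{lem:defect} gives $\Delta(t-1)\geq2(\kappa-6\eps)L>18\eps L$, a contradiction.

Hence $\Delta(M)-\Delta(s)\leq6\eps L$. So $|z,c_M|-|z,c_s|\geq(1-8\eps)L$, and the induction step follows.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

\begin{prop}\label{prop:pairs}
Let $X$ be a building and assume that $\ell>0$. There are $c,C>0$ and sets $\mathcal P_n\subset G\times G$ such that:
\begin{enumerate}
\item $(\mu^{*p}\otimes\mu^{*q})(\mathcal P_n)\to1$ as $n\to\infty$, for $p,q\in\{n,n+1\}$;
\item if $m\geq2$ and $(g_i,g_{i+1})\in\mathcal P_n$ for $1\leq i<m$, then
\[
d(o,g_1\cdots g_mo)\geq cmn-Cn.
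\]
\end{enumerate}
If $X$ is affine, $c$ can be any number in $(0,\ell)$.
\end{prop}

\begin{proof}
If $X$ is affine, we use Lemma \ref{lem:affine} with the vector $\lambda/\ell$ and $L=\ell n$. If $X$ is combinatorial, we have $0=\ell_0\leq\dots\leq\ell_D$ and $\ell_D>0$. Let $k$ be the least index with $\ell_k=\ell_D$. We use Lemma \ref{lem:comb} with $L=\ell_Dn$, $\kappa=(1-\ell_{k-1}/\ell_D)/2$ and $\eps=\kappa/16$.

Let $\mathcal P_n$ be the set of pairs $(g,h)$ such that $(o,go,gho)$ satisfies the hypotheses of the relevant lemma. That lemma then gives (2).

For (1), the elements $g$, $h$ and $gh$ have the laws of $Z_p$, $Z_q$ and $Z_{p+q}$. So all hypotheses follow from the laws of large numbers, except condition (3) of Lemma \ref{lem:comb}. For that condition, note that the triangle $(o,go,gho)$ has sides $\ell n+o(n)$, $\ell n+o(n)$ and $2\ell n+o(n)$, in probability. By $\CAT(0)$ comparison, $go$ is within $o(n)$ of $[o,gho]$, hence of a minimal gallery.
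\end{proof}

\begin{cor}\label{cor:free}
If $\mu$ is symmetric and $\ell>0$, two independent copies of $Z_n$ freely generate a Schottky subgroup with probability tending to $1$.
\end{cor}

\begin{proof}
Cut the two copies in halves, as $a=u_1u_2$ and $b=u_3u_4$. By symmetry, with probability tending to $1$, all pairs $(u_i^{\pm1},u_j^{\pm1})$ with $i\neq j$ belong to $\mathcal P_{\lfloor n/2\rfloor}$. A reduced word in $a,b$ expands to a word in the $u_i^{\pm1}$ in which consecutive letters have different indices. By Proposition \ref{prop:pairs}, the orbit map of the free group on $a,b$ is a quasi-isometric embedding. In particular the kernel of its map to $G$ is finite, hence trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Corollary \ref{cor:drift} we have $\ell>0$, so (ii) is Corollary \ref{cor:free}.

Cut $Z_n$ in halves, as $Z_n=uv$. We use the observation of \cite{HIJKW26,Sch26} that $vu$ has the same law as $uv$. With probability tending to $1$, both $(u,v)$ and $(v,u)$ belong to $\mathcal P_{\lfloor n/2\rfloor}$. Then
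\[
\lim_{m\to\infty}\frac1m\,d(o,Z_n^mo)\geq2c\lfloor n/2\rfloor .
\]
Since $Z_n$ is semi-simple, it is hyperbolic, and the left-hand side is its translation length.

Now let $X$ be affine, let $\tau$ be the translation vector of $Z_n$, and put $\theta_n=\theta(o,Z_no)$. Applying \eqref{eq:triangle} to the powers of $Z_n$, with $v=\tau$, gives $|\tau|^2\leq\langle\tau,\theta_n\rangle$. Hence $|\theta_n-\tau|^2\leq|\theta_n|^2-|\tau|^2$. Since $\theta_n/n\to\lambda$ and $c$ can be arbitrarily close to $\ell=|\lambda|$, this proves (i).
\end{proof}

\subsection{Tits alternative}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Lemma \ref{lem:countable} to the action on $\bar X$. On the resulting countable subgroup, choose a symmetric measure of full support with finite first moment. Its drift is positive by Corollary \ref{cor:drift}, and Corollary \ref{cor:free} provides a Schottky subgroup.
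\end{proof}

\section{Elementary actions}

In the affine case, the next lemma also follows from \cite[Theorem B]{Sch26}. We give a direct proof.

\begin{lem}\label{lem:almost}
A finitely generated group which almost fixes a point of a building fixes a point.
\end{lem}

\begin{proof}
For combinatorial buildings this is \eqref{eq:star}. A finitely generated group with a bounded orbit in an affine building fixes a point \cite[Main Result 1]{Str11}. Passing to the ultrapower, we may thus assume that $X$ is affine and complete. We argue by induction on $\dim X$, for arbitrary isometric actions.

Let $S$ be a finite generating set and suppose that there is no fixed point. Apply \ref{CL1} to the sets $\{x\mid\max_{s\in S}d(x,sx)\leq\eps\}$. We get $\xi\in\bd X$ in all their boundaries. The group fixes $\xi$ and preserves $b_\xi$.

Choose $\xi'$ opposite $\xi$. The union of the lines from $\xi'$ to $\xi$ splits as $Y\times\R$, where $Y$ is a complete affine building of smaller dimension \cite[\S4.8]{KL97}. Along any ray $r$ to $\xi$, the angle $\angle_{r(t)}(\xi,\xi')$ tends to $\pi$ \cite[II.9.8]{BH99}. By \eqref{eq:rigid} it is eventually equal to $\pi$, so $r$ enters $Y\times\R$. Hence $Y$ is the space of rays to $\xi$, where rays sharing a subray are identified. The group acts isometrically on $Y$, and the natural map $X\to Y$ is equivariant and $1$-Lipschitz.

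By induction there is a fixed point in $Y$, represented by a ray $r$. Each $s\in S$ preserves $b_\xi$ and sends $r$ to a ray sharing a subray with it. So $S$ fixes $r(t)$ for large $t$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mu$ be a symmetric admissible measure with finite support. By Corollary \ref{cor:free} its drift is zero.

We construct limits $X_i$ of $X$, with invariant closed convex subsets $Y_i\times\R^i$ carrying product actions of zero drift, by translations on $\R^i$. Start with the ultrapower $X_0=Y_0$. If $G$ preserves no flat in $Y_i$, it fixes a point of $\bd Y_i$ by Proposition \ref{prop:drift}. Let $X_{i+1}$ be the ultralimit of $X_i$ along a ray to this point; Lemma \ref{lem:ray} provides $Y_{i+1}$. Since $i\leq\dim X$, the process stops, and $G$ preserves a flat in some $X_i$.

By Lemma \ref{lem:flat}, a finite-index subgroup $G_0$ acts by translations on a flat of $X_i$. This defines $\chi$. A finitely generated subgroup of $\ker\chi$ fixes a point of $X_i$, so it almost fixes a point of $X$, and Lemma \ref{lem:almost} applies.

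If the stabilizers have bounded order, then $\ker\chi$ is finite. So $G_0$ is finitely generated and finite-by-abelian, hence virtually abelian. For a wandering action, the bound on the rank follows from semi-simplicity and the flat torus theorem \cite[II.7.1]{BH99}.
\end{proof}

\section{Counterexamples in dimension two}

We conclude with the proof of Theorem \ref{D}. The groups are direct limits of hyperbolic groups, as in the constructions of Gromov \cite{Gro87} and Olshanskii \cite{Ols93}. Our task is to keep a $2$-dimensional $\CAT(0)$ metric at every stage. To add a relation, we first flatten the complex, which creates an excess of angle at each vertex. We then spend this excess to attach cones, folded together where their bases overlap. Flattening and folding were used by Brown \cite{Bro16a,Bro16b}, the latter for uniform small cancellation presentations over free groups. We use a form of folding that can be repeated indefinitely.

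\subsection{Models}

\begin{Def}
A \emph{model} is a triple $(G,X,o)$ as follows. For some $\kappa>0$, $X$ is a $\CAT(-\kappa)$ complex which is a union of convex polygons of curvature $-\kappa$, with every edge in at least two polygons. The group $G$ acts properly and cocompactly by cellular isometries, and $o\in X$.
\end{Def}

For a simply connected complex of this kind, the curvature condition means that all links have girth at least $2\pi$ \cite[II.5.4, II.5.6]{BH99}. In a model, geodesics can be extended \cite[II.5.10]{BH99}. So $\bd X$ is infinite, and $G$ is a non-elementary hyperbolic group.

\begin{Def}
Let $S\subset G$ be finite and $r,\eps>0$. A model $(G',X',o')$, where $G'$ is a quotient of $G$, is an \emph{$(S,r,\eps)$-successor} of $(G,X,o)$ if the following hold.
\begin{enumerate}[label=(\alph*)]
\item\label{sa} $d(o',so')\leq d(o,so)$ for $s\in S$.
\item\label{sb} Let $x'\in X'$, and let $T$ be the set of elements of $G'$ moving $x'$ by at most $r$. Either $T$ generates a finite group, or there is $x\in X$ such that each $g'\in T$ has a preimage $g\in G$ with
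\[
d(x,gx)\leq(1+\eps)\,d(x',g'x').
\]
For $x'=o'$, the second option holds with $x=o$.
\end{enumerate}
\end{Def}

\subsection{Flattening}\label{sec:flatten}

Fix $S$ and finitely many geodesic segments of $X$, including the segments $[o,so]$ for $s\in S$. Each polygon meets finitely many of their translates. We can therefore subdivide $X$ equivariantly into triangles so that these segments become edge paths, and so that the stabilizer of a cell fixes it pointwise.

For $R^{-2}\leq\kappa/2$, let $X_R$ be obtained by replacing each triangle with the triangle of curvature $-R^{-2}$ having the same side lengths. There is $\eta\in(0,1)$, independent of $R$, such that every angle increases by at least $\eta$. So $X_R$ is $\CAT(-R^{-2})$, and
\begin{equation}\label{eq:slack}
\parbox{0.82\textwidth}{two distinct edges at a vertex of $X_R$ are at distance at least $\eta$ in its link, and at least $\pi+\eta$ if their union is geodesic in $X$.}
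\end{equation}
By Reshetnyak's majorization theorem \cite{Res68}, applied to one triangle in each orbit, the identity of the $1$-skeleton extends to an equivariant $1$-Lipschitz map $X_R\to X$. Thus $(G,X_R,o)$ is an $(S,r,\eps)$-successor for all $r$ and $\eps$.

\subsection{Attaching cones}

\begin{prop}\label{prop:fill}
Let $(G,X,o)$ be a model subdivided as above, and let $r,\eps>0$. There are $\delta,R_0>0$ with the following property. Let $R\geq R_0$, let $w\in G$ be a hyperbolic element whose axis $L_0$ lies in the $1$-skeleton, and let $N$ be the normal closure of $w$. Assume that:
\begin{enumerate}
\item distinct translates of $L_0$ intersect in a set of diameter at most $\delta R$;
\item $N$ is torsion-free, and its non-trivial elements stabilizing $L_0$ have translation length at least $8R$.
\end{enumerate}
Then $G/N$ is the group of an $(S,r,\eps)$-successor. If $G$ is torsion-free and the stabilizer of $L_0$ is $\langle w\rangle$, then $G/N$ is torsion-free.
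\end{prop}

\begin{proof}
Put $\beta=\eta/4$. We choose $\sigma$ and $\delta$ small and then $R_0$ large, in this order and independently of $w$.

\smallskip\noindent\emph{Step 1: cones.}
Let $L$ be a translate of $L_0$. For each edge $e$ of $L$, take the isosceles triangle of curvature $-R^{-2}$ with base $e$ and legs of length $R$. Glue consecutive triangles along their legs to form a cone $C_L$. If $e$ has length $l$, the angle $\psi$ at the apex satisfies $\sinh(l/2R)=\sinh(1)\sin(\psi/2)$. So
\begin{equation}\label{eq:apex}
\psi\geq\frac{l}{R\sinh1},
\end{equation}
and the base angles tend to $\pi/2$ as $R\to\infty$.

Let $\pr$ be the projection to $L$ along the geodesics issued from the apex. Let $C_L(t)$ be the set of points at distance at least $(1-t)R$ from the apex. For $\sigma$ small and $R$ large, $\pr$ multiplies the lengths of paths in $C_L(3\sigma)$ by at most $1+\eps$. We also require $\sigma R>r$.

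\smallskip\noindent\emph{Step 2: tents.}
Let $I$ be an edge path in $L$ of length at most $2\delta R$. After rescaling by $1/R$, the triangles over $I$ develop into a thin sector of the unit disc of $\mathbb H^2$, with the vertices of $I$ on the unit circle. Consider the chords making an angle $\beta$ with this circle. They are the tangents to a smaller concentric circle, so an interior point $z$ near the unit circle lies on exactly two of them. Their endpoints nearest to $z$ bound a short arc $J(z)$, which contains the radial projection of $z$. For $z$ on the circle, put $J(z)=\{z\}$.

The \emph{tent} $P(I)$ is the set of $z\in C_L$ such that $J(z)$ lies in the arc spanned by $I$. For $\delta$ small and $R$ large, it is the convex polygon bounded by $I$ and by segments of two chords issued from the endpoints of $I$, and it lies in $C_L(\sigma)$. The exterior angle $\phi$ at its top is at most $\pi/2$, since $\phi\to2\beta$ as $\delta\to0$. The tent and the map $\pr\colon P(I)\to I$ depend only on $I$, not on $L$. From the definition,
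\begin{equation}\label{eq:tents}
P(I)\cap P(I')=P(I\cap I'),
\end{equation}
where the tent of a vertex is that vertex.

\smallskip\noindent\emph{Step 3: gluing.}
Attach each $C_L$ to $X_R$ along $L$. Whenever two distinct lines intersect in an edge path $I$, identify the two copies of $P(I)$. By \eqref{eq:tents} these identifications form an equivalence relation, and each cone embeds in the resulting space $\dot X$. Cutting along the legs and the sides of the tents, and subdividing, makes $\dot X$ a complex with finitely many $G$-orbits of cells. The projections define an equivariant map $\pr$ from the complement of the apices to $X_R$.

The space $\dot X$ is simply connected. Indeed it is built from $X_R$ by adding the tents in order of their number of edges, and then the cones. Each piece is simply connected and is attached along a connected subcomplex.

\smallskip\noindent\emph{Step 4: links.}
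We check that, away from the apices, links have girth at least $2\pi$. A point outside $X_R$ which lies in only one cone has a circle of length $2\pi$ as its link. Let $z\notin X_R$ lie in several cones, and let $I$, with endpoints $p$ and $q$, be the smallest edge path with $z\in P(I)$. If $z$ is interior to $P(I)$, its link is again such a circle. If $z$ is on a side of $P(I)$ and is not the top, its link consists of at least two arcs of length $\pi$ with common endpoints.

Suppose that $z$ is the top of $P(I)$. Let $L\supset I$ continue with the edge $e$ beyond $p$ and the edge $e'$ beyond $q$. In $C_L$, the two chords through $z$ define four directions: $d_p$ and $d_q$, pointing to $p$ and $q$, and their respective opposites $u_{e'}$ and $u_e$. They cut the circle into the following arcs.
\[
\begin{array}{c|cccc}
\text{arc}&d_pd_q&d_pu_e&d_qu_{e'}&u_eu_{e'}\\\hline
\text{length}&\pi-\phi&\phi&\phi&\pi-\phi\\
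\text{smallest tent}&P(I)&P(e\cup I)&P(I\cup e')&P(e\cup I\cup e')
\end{array}
\]
So the link of $z$ is a simple bipartite graph, with parts $\{d_p\}\cup\{u_{e'}\}_{e'}$ and $\{d_q\}\cup\{u_e\}_e$. The edges $d_pu_e$ and $d_qu_{e'}$ form two disjoint stars, and every other edge joins one star to the other. A cycle therefore has at least four edges, at least two of which have length $\pi-\phi$. As $\phi\leq\pi/2$, its length is at least $2\pi$.

At an interior point of an edge of $X_R$, the link gains at most one arc of length $\pi$ between the two directions of the edge. At an interior point of a triangle, nothing changes.

Finally let $v$ be a vertex of $X_R$. For each edge $e$ at $v$ lying on a line, the tent $P(e)$ adds to the link an arc from $e$ to a new point $\hat e$. Its length tends to $\beta$ as $R\to\infty$. For each pair $\{e,e'\}$ of edges at $v$ lying on a common line, $P(e\cup e')$ adds a single \emph{middle arc} from $\hat e$ to $\hat e'$, of length $\pi-2\beta$. A cycle with no middle arc lies in the old link. For the other cycles we use \eqref{eq:slack}.
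\begin{itemize}
\item A cycle with one middle arc, from $\hat e$ to $\hat e'$, must join $e'$ to $e$ in the old link. Its length is at least $\pi-2\beta+\pi+\eta>2\pi$.
\item A cycle with two middle arcs must join two distinct edges in the old link, since two middle arcs never have the same endpoints. Its length is at least $2(\pi-2\beta)+\eta=2\pi$.
\item A cycle with at least three middle arcs has length at least $3(\pi-2\beta)>2\pi$.
\end{itemize}
None of the links just described has a vertex of valence one.

\smallskip\noindent\emph{Step 5: the quotient.}
Put $X'=\dot X/N$ and $G'=G/N$, and let $o'$ be the image of $o$. The stabilizer in $G$ of a point $z$ which is not an apex fixes $\pr(z)$, so it is finite. By (2), $N$ acts freely away from the apices, and the links there are unchanged. The link of an apex becomes a circle, of length at least $8/\sinh1>2\pi$ by (2) and \eqref{eq:apex}. Since $N$ is generated by elements fixing apices, $X'$ is simply connected \cite{Arm65}. Hence $X'$ is $\CAT(-R^{-2})$.

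The group $G'$ has finitely many orbits of cells, with finite stabilizers, so $(G',X',o')$ is a model. If $G$ is torsion-free and the stabilizer of $L_0$ is $\langle w\rangle$, then $G'$ acts freely, hence is torsion-free.

\smallskip\noindent\emph{Step 6: displacements.}
Condition \ref{sa} holds because the segments $[o,so]$ are edge paths. For \ref{sb}, let $V_t$ be the union of $X_R$ and all the sets $C_L(t)$. The complement of $V_\sigma$ is a disjoint union of balls around the apices. Lift $x'$ to $\dot x\in\dot X$. For $g'\in T$, the geodesic $[x',g'x']$ lifts to a path of the same length from $\dot x$ to $g\dot x$, for some preimage $g$ of $g'$.

If $\dot x\in V_{2\sigma}$, this path stays in $V_{3\sigma}$. Applying $\pr$ and then the map $X_R\to X$ gives the second option of \ref{sb}, with $x=o$ when $\dot x=o$. Otherwise the path stays in one of the balls. Then all elements of $T$ fix the same apex of $X'$, so they generate a finite group.
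\end{proof}

\subsection{Choice of the relations}

\begin{lem}\label{lem:torsion}
Let $(G,X,o)$ be a model and $g\in G$. For all $S,r,\eps$ there is an $(S,r,\eps)$-successor in which $g$ has finite order.
\end{lem}

\begin{proof}
We may assume that $g$ has infinite order. Subdivide so that its axis $L_0$ lies in the $1$-skeleton. Finitely many translates of $L_0$ pass through each edge. Two distinct translates cannot share a ray, since $G$ is hyperbolic. So their intersections have bounded diameter, and condition (1) of Proposition \ref{prop:fill} holds for some $R\geq R_0$.

Only finitely many conjugacy classes of $G$ have translation length less than $8R$. Let $F$ be a set of representatives of the non-trivial ones. We use the following case of the Dehn filling theorem \cite[Theorem 1.1]{Osi07}: in a hyperbolic group, given $g$ of infinite order and a finite set $F\not\ni1$, the normal closure of some power $g^n$, $n\geq1$, is disjoint from $F$. Then $w=g^n$ satisfies (2).
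\end{proof}

\begin{lem}\label{lem:relation}
Let $(G,X,o)$ be a model with $G$ torsion-free, and let $a,b\in G$. After at most two passages to a successor, with arbitrary prescribed parameters, we reach a torsion-free quotient in which $a$ and $b$ satisfy a non-trivial relation.
\end{lem}

\begin{proof}
We may assume that $a$ and $b$ freely generate a free group. Put the axis of $a$ in the $1$-skeleton and flatten. This is the first successor, which we again call $X$. At a vertex $v$ of the axis, its two directions are at distance greater than $\pi$ in the link.

Put $c_i=a^nb^ia^n$ for $i=1,2$. As $n\to\infty$, the points $c_iv$ and $c_i^{-1}v$ converge to the attracting and repelling points of $a$. So for large $n$ the directions of $[v,c_i^{-1}v]$ and $[v,c_jv]$ are at distance greater than $\pi$, for all $i,j$. Subdivide so that the segments $[v,c_iv]$ become edge paths. They project to loops in $X/G$, all of whose concatenations are locally geodesic.

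The elements $A=c_1c_2$ and $B=c_2c_1$ give two distinct loops with the same number $p$ of edges. For each of the $2^M$ positive words $w$ of length $M$ in $A,B$, the axis of $w$ lies in the $1$-skeleton and covers the cyclic edge path spelled by $w$. Put $t=p\lceil\sqrt M\rceil$, with $M$ large. Call $w$ \emph{bad} if some path of $t$ edges occurs twice in this cyclic path, in either orientation.

In a bad word, one of the two occurrences is determined by the edges outside it. If the orientations agree, this holds for the one starting at most half a turn after the other, by reading it edge by edge. If they are opposite, the occurrences are disjoint, because the path does not backtrack and no edge is inverted. This occurrence contains at least $\sqrt M-2$ whole letters. So there are at most $2(Mp)^2\,2^{M-\sqrt M+2}<2^M$ bad words.

Take $w$ not bad. The stabilizer of its axis is $\langle w\rangle$, and distinct translates of the axis share fewer than $t=O(\sqrt M)$ edges. Its translation length $|w|$ grows linearly with $M$. For $M$ large, Proposition \ref{prop:fill} applies with $R=|w|/8$.
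\end{proof}

\subsection{Proof of Theorem \ref{D}}

Let $G_0$ be a closed surface group acting on an equivariant triangulation $X_0$ of $\mathbb H^2$, and let $S$ be a finite generating set. Choose $m_0\in(0,1/2)$ such that $2m_0$ is less than the systole. Choose $\eps_k>0$ with $\prod_k(1+\eps_k)\leq2$. We construct models $(G_k,X_k,o_k)$, the model of index $k+1$ being an $(S,k+1,\eps_k)$-successor of that of index $k$. For (i), we enumerate the elements of $G_0$ and apply Lemma \ref{lem:torsion} to each in turn. For (ii), we enumerate the pairs of elements and apply Lemma \ref{lem:relation}.

Let $G$ be the direct limit of the groups $G_k$. In case (i) it is a torsion group. In case (ii) it is torsion-free and has no non-abelian free subgroup. In neither case is it virtually abelian. Indeed it would then be finitely presented, hence equal to some $G_k$, which is non-elementary hyperbolic.

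Let $(X,o)=\lim_\omega(X_k,o_k)$. This is a complete $\CAT(0)$ space of dimension at most $2$. By \ref{sa}, $G_0$ acts on $X$, and the action factors through $G$.

\smallskip\noindent\emph{The action is metrically proper.}
Let $\rho>0$ and fix $k_0\geq2\rho$. If $d(o,go)<\rho$, then $g$ has a preimage in $G_k$ moving $o_k$ by less than $\rho$, for some $k\geq k_0$. Applying \ref{sb} repeatedly, we find a preimage in $G_{k_0}$ moving $o_{k_0}$ by at most $2\rho$. There are finitely many such elements. Since $G$ is infinite, its orbits are in particular unbounded.

\smallskip\noindent\emph{A finite set $T\subset G$ moving some point by less than $m_0$ generates a finite group.}
For some $k$, preimages of the elements of $T$ move a point of $X_k$ by less than $m_0$. Apply \ref{sb} repeatedly. Either at some stage the preimages generate a finite group, or we reach elements of $G_0$ moving a point by less than $2m_0$, which are trivial. This proves the claim. In case (ii) it shows that the action is free.

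\smallskip\noindent\emph{There is no finite orbit in $\bd X$.}
Suppose that a finite-index subgroup $H$ fixes a point of $\bd X$. By Lemma \ref{lem:ray}, $H$ acts on a subset $Y\times\R$ of a limit of $X$. Here $\dim Y\leq1$, so $Y$ is an $\R$-tree. As $H$ is finitely generated and has no non-abelian free subgroup, a subgroup $H_1$ of index at most $2$ fixes a point or an end of $Y$ \cite{CM87}. So every finitely generated subgroup of $[H_1,H_1]$ fixes a point of $Y\times\R$. It then almost fixes a point of $X$, and is finite by the previous claim.

In case (ii), $[H_1,H_1]$ is therefore trivial. In case (i) it has finite index in $H_1$, so it is finitely generated, hence finite. Either way $G$ is virtually abelian, a contradiction.

\smallskip
The action is thus non-elementary. Since $G$ has no non-abelian free subgroup, $X$ is not a tree, and $\dim X=2$. Finally, an amenable group would fix a point of $\bd X$ or preserve a flat \cite[Theorem 1.6]{CL10}. The second option is also excluded, since a proper action on a flat would make $G$ virtually abelian. \qed

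\end{document}
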